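\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[A Weyl bound for resonances in rank one]{A Weyl bound for the resonances of geometrically finite rank one manifolds and their covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a geometrically finite real, complex, quaternionic or octonionic hyperbolic manifold of dimension $n+1$, with rational cusps of any rank, has $O(R^{n+1})$ resonances in the disc of radius $R$. A cover of degree $D$ has $O(DR^{n+1})$ of them, with a constant depending only on the base. Both exponents are optimal.
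\end{abstract}
\maketitle

\section{Introduction}

This paper gives an upper bound of Weyl order for the number of resonances of geometrically finite locally symmetric manifolds of rank one, uniformly over all their finite covers. The cusps may have any rank and non-abelian fundamental group. We only ask that they be \emph{rational}, meaning that each parabolic subgroup has a unipotent subgroup of finite index. This holds for every geometrically finite subgroup of a lattice, and for all geometrically finite real hyperbolic manifolds of dimension $2$ or $3$.\\

Most of what is known concerns a fixed real hyperbolic manifold, of dimension $n+1$. The resolvent of the Laplacian was continued to $\cc$ by Mazzeo and Melrose \cite{MM} in the absence of cusps, and by Guillarmou and Mazzeo \cite{GM} in general. The bound $O(R^{n+1})$ for its poles is due to Guillop\'e and Zworski \cite{GZ} for surfaces and to Patterson and Perry \cite{PP} for convex cocompact groups; see also Cuevas and Vodev \cite{CV}. With rational cusps of non-maximal rank, Guillarmou \cite{Gu} obtained $O(R^{n+2})$. Borthwick and Guillarmou \cite{BG} improved this to $O(R^{n+1}(\log R)^{n+2})$, allowing Diophantine cusps as well. They left open whether the logarithm can be removed, even in the rational case, and suggested trying transfer operators.

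The dependence on the cover matters for congruence subgroups of thin groups, and has been studied for surfaces. For Schottky surfaces, Jakobson and Naud \cite{JN} proved $O(DR^2\log D)$ for congruence covers of prime level, and Pohl and Soares \cite{PS} proved $O(DR^2)$ for all covers of degree $D$. Borthwick \cite{Bo} gave a geometric constant in the limit $R\to\infty$, and Doll, Fedosova and Pohl \cite{DFP} treated a fixed unitary twist.

Much less is available for the other spaces of rank one. Epstein, Melrose and Mendoza \cite{EMM} studied the resolvent on strictly pseudoconvex domains. For the classical spaces, Bunke and Olbrich continued the resolvent kernel of convex cocompact quotients \cite{BO2} and the Eisenstein series of a large class of geometrically finite ones \cite{BO1}. We know of no published polynomial bound on resonances in these geometries when there are cusps of non-maximal rank.\\

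Let $\hh$ be the hyperbolic space of $\kk$-dimension at least $2$, where $\kk$ is the algebra of real numbers, complex numbers, quaternions or octonions. The metric is normalized so that the maximal sectional curvature is $-1$. We set
\[n+1=\dim_\rr\hh,\qquad q=\dim_\rr\kk-1,\qquad Q=n+q .\]
Let $\Gamma$ be a torsion-free discrete group of isometries of $\hh$, geometrically finite in the sense of \cite{Bow1}, and let $X=\Gamma\backslash\hh$. Our first statement makes sense of the resonances of $X$. For $\kk=\rr$ it is contained in \cite{Gu,GM}.

\begin{theo}\label{cont}
If $X$ is geometrically finite with rational cusps, the resolvent
\[R_X(s)=(\Delta_X-s(Q-s))^{-1}:L^2_{\rm comp}(X)\to L^2_{\rm loc}(X),\qquad \Re s>Q,\]
has a meromorphic continuation to $\cc$ whose polar parts have finite rank.
\end{theo}

Let $\mc N_X(R)$ be the number of poles in $\{|s|\leq R\}$, counted with the multiplicity defined in Section \ref{count}. This multiplicity is at least the rank of the residue, and at least the dimension of the sum of the ranges of all polar coefficients. The main result is the following.

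\begin{theo}\label{main}
Let $X$ be as in Theorem \ref{cont}. There is a constant $C$ such that, for every finite cover $X'\to X$, of degree $D$, and every $R\geq1$,
\[\mc N_{X'}(R)\leq C\,D\,R^{n+1}.\]
\end{theo}

Neither exponent can be lowered. This follows from Weyl's law for compact quotients in each of the four geometries, and from the lower bound of \cite{PS} for Schottky surfaces. The special case $\kk=\rr$, $D=1$ removes the logarithm of \cite{BG} for rational cusps. Irrational cusps are not treated here.\\

The proof sums the Poincar\'e series of the Green function along a tree structure on $\Gamma$ with finitely many types. This kind of coding goes back to Cannon \cite{Ca}, its use for Poincar\'e series to Pollicott and Sharp \cite{PoS}, and a version for relatively hyperbolic groups is due to Dussaule \cite{Du}. The resulting transfer operator acts on holomorphic functions, as in \cite{GLZ}, and involves no cut-off, so it preserves solutions of the eigenvalue equation. The indicial equation of \cite{MM} then reduces the count to a determinant on the $n$-dimensional boundary.

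The infinite sums coming from cusps are continued by subtracting Taylor polynomials, as Mayer \cite{Ma} did for the Gauss map. As in \cite{Gu,BG}, we estimate singular values through a Fourier decomposition in the cusp and conclude by Jensen's formula. The new point in this step is to decompose along a central series of the cusp group, one circle at a time. A frequency $\omega$ costs a factor $(R/|\omega|)^{CR}$, and small frequencies are so rare that no factor $\log R$ or $\log D$ is lost.\\

Throughout, $C$ and $c$ are positive constants which may change from line to line and never depend on $R$ or on the cover. We write $H^\infty(W;V)$ for the space of bounded holomorphic functions from $W$ to $V$, with the supremum norm.

\section{Geometry of the space and of the group}

The formulas of the first two subsections are classical; see \cite[\S19]{Mo}, \cite{CDKR} and \cite{ADY}.

\subsection{The ball model}
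We identify $\hh$ with the unit ball of $\rr^{n+1}$, seen as a power of $\kk$, and write $z=(z_1,z')$ with $z_1\in\kk$. The stabilizer of the origin $o$ acts orthogonally, and transitively on spheres. With $\rho(z)=1-z\cdot z$,
\begin{equation}\label{dist}
\cosh^2d(x,z)=\frac{\Psi(x,z)}{\rho(x)\rho(z)} .
\end{equation}
Here $\Psi(x,\cdot)$ is a real polynomial of degree at most $2$, depending continuously on $x$ in the closed ball, and $\Psi((r,0),z)=|1-rz_1|^2$ for real $r$. The transvection sending $o$ to $(r,0)$ is
\[z\mapsto (r,0)+(1+rz_1)^{-1}\big((1-r^2)z_1,\sqrt{1-r^2}\,z'\big).\]
By the Cartan decomposition, every isometry $g$ therefore satisfies
\begin{equation}\label{iso}
gz=go+\rho(go)^{1/2}\frac{P_g(z)}{\Psi(g^{-1}o,z)},\qquad
J_g(z):=\frac{\rho(gz)}{\rho(z)}=\frac{\rho(go)}{\Psi(g^{-1}o,z)},
\end{equation}
where $P_g$ is a polynomial map of degree at most $2$ with coefficients bounded independently of $g$. We extend all these rational expressions to $z\in\cc^{n+1}$.

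\subsection{Horospherical coordinates}
Fix $\xi\in\pl\hh$. The unipotent isometries fixing $\xi$ form a group $N=\rr^{n-q}\times\rr^q$, with law $(v,w)(v',w')=(v+v',w+w'+\frac12[v,v'])$. There are coordinates $\zeta=(v,w,t)\in N\times[0,\infty)$ on $\overline\hh\setminus\{\xi\}$ in which $N$ acts by left multiplication. Give $v$ the weight $1$, give $w$ and $t$ the weight $2$, and put
\[\Phi(\zeta)=(1+t+v\cdot v/4)^2+w\cdot w .\]
The coordinate map $\mc C_\xi:\zeta\mapsto z$ satisfies $\mc C_\xi(0)=-\xi$ and
\begin{equation}\label{cayley}
\mc C_\xi(\zeta)=\xi+P_\xi(\zeta)/\Phi(\zeta),\qquad \rho(\mc C_\xi\zeta)=4t/\Phi(\zeta),
\end{equation}
with $P_\xi$ polynomial of weighted degree at most $3$. The components of $\mc C_\xi^{-1}$ are polynomials divided by $\Psi(\xi,z)$, and $t=\rho(z)/\Psi(\xi,z)$. The Laplacian is given by
\begin{equation}\label{lap}
-\tfrac14\Delta=(t\pl_t)^2-\tfrac Q2t\pl_t+t\mc L_1+t^2\mc L_2,
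\end{equation}
where $\mc L_1,\mc L_2$ are operators of order at most $2$ on $N$, with polynomial coefficients.

By the Iwasawa decomposition, an isometry $\gamma$ is a rotation followed by a map which is affine in $\zeta$ and multiplies $t$ by a constant $c_\gamma>0$. Hence $\zeta_\gamma(z):=\mc C_\xi^{-1}(\gamma z)$ has denominator $\Psi(\gamma^{-1}\xi,z)$, its $t$ component is $c_\gamma\rho(z)/\Psi(\gamma^{-1}\xi,z)$, and for $\la\in N$
\begin{equation}\label{family}
\la\gamma z=\mc C_\xi(\la\zeta_\gamma(z)),\qquad
J_{\la\gamma}(z)=\frac{4c_\gamma}{\Psi(\gamma^{-1}\xi,z)\,\Phi(\la\zeta_\gamma(z))}.
\end{equation}

For $\zeta\in\cc^{n+1}$ let $\br\zeta=1+|v|+|w|^{1/2}+|t|^{1/2}$. For real $\la\in N$ and complex $\zeta$,
\begin{equation}\label{coerc}
\br{\la\zeta}\leq C(\br\la+\br\zeta),\qquad \Re\Phi(\la\zeta)\geq c\br\la^4-C\br\zeta^4 .
\end{equation}
The second bound follows from Young's inequality, since each monomial of $\Phi(\la\zeta)-\Phi(\la)$ involves $\zeta$ and has weighted degree at most $4$. By volume comparison, a discrete subgroup of $N$ has $O(T^Q)$ elements with $\br\la\leq T$.

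\subsection{A coding of the group}
We call \emph{cusp family} a set of pairs $\{(\la\gamma,b):\la\in\Lambda'\}$, where $\gamma\in\Gamma$ and the index $b$ are fixed, and $\Lambda'$ is the complement of a finite set in an infinite unipotent subgroup $\Lambda\subset\Gamma$.

\begin{prop}\label{coding}
There are finitely many sets $T_0=\Gamma,T_1,T_2,\dots\subset\Gamma$, each containing the identity $e$, and a constant $C_0$ with the following property. For every $\ell>C_0$ and every $a$ there is a partition
\begin{equation}\label{part}
T_a=F_a\sqcup\bigsqcup_{(g,b)\in E_a}gT_b ,
\end{equation}
where $F_a$ is finite and $E_a$ is the disjoint union of a finite set and finitely many cusp families. For $(g,b)\in E_a$ and $h\in T_b$ we have $b\neq0$ and
\begin{equation}\label{add}
d(o,go)\geq\ell,\qquad d(o,gho)\geq d(o,go)+d(o,ho)-C_0 .
\end{equation}
\end{prop}

\begin{proof}
The group $\Gamma$ is finitely generated, and hyperbolic relative to representatives $H_i$ of its finitely many conjugacy classes of maximal parabolic subgroups \cite{Bow1,Bow2}. Let $\|g\|$ and $d_S$ be the word length and word metric for a finite symmetric generating set $S$. Let $|g|$ be the word length for $S\cup\bigcup H_i$; paths and geodesics refer to the Cayley graph of this larger set. The cosets $gH_i$ are called peripheral.

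Call a path admissible if it is a geodesic, or a geodesic followed by an edge in a peripheral coset that the geodesic meets only at its end point. We use two known facts. The first is bounded coset penetration \cite[Theorem 3.23]{Os}. For each $k$ there is $\kappa(k)\geq1$, increasing in $k$, such that two admissible paths from $e$ whose end points are within $d_S$-distance $k$ satisfy:
\begin{itemize}
\item[(i)] if both are geodesics, each vertex of one is within $d_S$-distance $\kappa(k)$ of a vertex of the other;
\item[(ii)] if one has an edge of $d_S$-length greater than $\kappa(k)$, the other has an edge in the same peripheral coset.
\end{itemize}
The second fact \cite[\S7]{Hr} is:
\begin{itemize}
\item[(iii)] if $g$ is a vertex of a geodesic from $e$ to $g'$, then $go$ lies within a bounded distance of the segment $[o,g'o]\subset\hh$.
\end{itemize}

Put $\kappa=\kappa(0)$. For a peripheral coset $Z$ let $\min Z$ be the set where $|\cdot|$ is minimal. The other elements of $Z$ are longer by exactly one. If $y,y'\in\min Z$, a geodesic from $e$ to $y'$ has no edge in $Z$. Comparing it with a geodesic to $y$ followed by the edge $(y,y')$, we get $d_S(y,y')\leq\kappa$ from (ii).

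For $x\neq e$ let $\mathrm{Pred}(x)$ be the set of neighbours $y$ of $x$ with $|y|=|x|-1$. Suppose that one of them has $d_S(x,y)>\kappa$, and let $Z$ be the coset containing this edge. By (ii), every geodesic from $e$ to $x$ has an edge in $Z$, necessarily its last one. Thus $\mathrm{Pred}(x)=\min Z$. In all cases, $\mathrm{Pred}(x)$ has $d_S$-diameter at most $2\kappa$.

Since $\Gamma$ is torsion-free, it acts freely on its non-empty finite subsets by left translation. We can thus select a point in each such subset, equivariantly. Let the parent of $x$ be the point selected in $\mathrm{Pred}(x)$. This makes $\Gamma$ a tree rooted at $e$ whose branches are geodesics. Let $T(g)$ be the subtree formed by $g$ and its descendants, translated by $g^{-1}$, and let $\theta_g(u)=|gu|-|g|$.

We claim that there are only finitely many trees $T(g)$. Choose $k_0\geq2\kappa$ so that each $H_i$ contains some $u_i$ with $\kappa<\|u_i\|\leq k_0$. Then $y\in\min(yH_i)$ if and only if $\theta_y(u_i)=1$. For $\|u\|>\kappa$, we have $y\in\mathrm{Pred}(yu)$ if and only if $u\in H_i$ and $y\in\min(yH_i)$ for some $i$. Whenever $y\in\mathrm{Pred}(yu)$,
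\[\mathrm{Pred}(yu)=y\,\{v:\ \|v\|\leq2\kappa,\ \theta_y(v)=0,\ |v^{-1}u|=1\}.\]
So the restriction of $\theta_y$ to $\{\|u\|\leq k_0\}$ determines for which $u$ the element $yu$ is a child of $y$. Now let $k_1=\kappa(k_0)$. If $h\in T(g)$ and $\|u\|\leq k_0$, then (i) gives
\[|ghu|-|g|=\min_{\|v\|\leq k_1}\big(\theta_g(v)+|v^{-1}hu|\big).\]
By induction on $|h|$, the tree $T(g)$ is determined by the restriction of $\theta_g$ to $\{\|v\|\leq k_1\}$. There are finitely many such restrictions, which proves the claim.

Next consider the children of an element $g$. All but finitely many lie in the cosets $Z=gH_i$. If $x\in Z$ and $d_S(g,x)>\kappa(k_1)$, then $x$ is a child of $g$ exactly when $g$ is the point selected in $\min Z$. In that case, by (ii), every geodesic from $e$ to $xu$ with $\|u\|\leq k_1$ has an edge in $Z$, and hence $\theta_x(u)=\min_{h\in H_i}|hu|$. This does not depend on $x$. Therefore either $g$ has finitely many children in $Z$, or all but finitely many $x\in Z$ are children of $g$ with one and the same tree $T(x)$.

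Let $T_1,T_2,\dots$ be the distinct trees $T(g)$, and let $T_0$ be an extra copy of $T(e)$. Let $F_a$ be the set of $h\in T_a$ such that $h$ and all its ancestors in $T_a$ move $o$ by less than $\ell$. It is finite by discreteness. Let $E_a$ consist of the pairs $(g,b)$ where $g\notin F_a$ is a child of an element of $F_a$ and $T_b$, $b\geq1$, is the translated subtree at $g$. Then \eqref{part} holds, and \eqref{add} follows from (iii). Finally, by rationality, $hH_i=(hH_ih^{-1})h$ is a finite disjoint union of sets $\Lambda\gamma$ with $\Lambda$ unipotent. So $E_a$ has the stated form.
\end{proof}

Since $\ell>C_0$, iterating \eqref{part} writes each element of $\Gamma$ in exactly one way as
\begin{equation}\label{words}
g_1\cdots g_kh,\qquad k\geq0,\quad a_0=0,\quad (g_j,a_j)\in E_{a_{j-1}},\quad h\in F_{a_k}.
\end{equation}

\section{Transfer operator and estimates}

\subsection{The transfer operator}\label{setup}
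Fix a closed ball $\mc O\subset\hh$ centred at $o$. Put $K_0=\pl\hh$, and for $a\geq1$ let $K_a$ be the closure of $T_a\mc O$ in $\overline\hh$. By \eqref{dist} and \eqref{add}, $\Psi(g^{-1}o,\cdot)$ is bounded below on $K_b$ for $(g,b)\in E_a$, by a positive constant independent of $\ell$. Let $W_a$ be the open $\eps_0$-neighbourhood of $K_a$ in $\cc^{n+1}$. For $\eps_0$ and $c$ small and independent of $\ell$,
\begin{gather}
\Re\Psi(g^{-1}o,z)\geq c\quad\text{for }(g,b)\in E_a,\ z\in W_b,\label{lower}\\
\Re\Psi(x,z)\geq c,\quad |\rho(x)\rho(z)|\leq c/2\quad\text{for }x\in\mc O,\ z\in W_0.\label{lower0}
\end{gather}

Near $\xi\in\pl\hh$ we use as holomorphic coordinates $\rho$ and $n$ orthonormal linear coordinates on $\xi^\perp$. Let $\dd(\xi,\delta)$ be the polydisc of radius $\delta$ in this chart. Fix $\delta<1$ so that $\dd(\xi,\delta)$ lies within distance $\eps_0/2$ of $\xi$. By \eqref{iso} and \eqref{lower}, we can now fix $\ell$ so large that for all $(g,b)\in E_a$, with $\xi_g=go/|go|$,
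\begin{equation}\label{contract}
gW_b\subset\dd(\xi_g,\delta/2),\qquad \dd(\xi_g,\delta)\subset W_a,\qquad |J_g|\leq1/2\ \text{ on }W_b .
\end{equation}

Consider a cusp family $\{(\la\gamma,b):\la\in\Lambda'\}\subset E_a$, and let $\xi$ be the fixed point of $\Lambda$. Letting $\la\to\infty$ shows that $\xi\in K_a$ and that $\Re\Psi(\gamma^{-1}\xi,\cdot)\geq c$ on $W_b$. So $\dd(\xi,\delta)\subset W_a$, and $\zeta_\gamma(W_b)$ lies in a bounded open set $\Omega$. By \eqref{cayley} and \eqref{coerc}, $|\la\gamma z-\xi|\leq C/\br\la$ on $W_b$ for large $\la$. After moving finitely many pairs to the finite part of $E_a$, we may assume that for $\la\in\Lambda'$
\begin{equation}\label{far}
\br\la\geq4,\qquad \Re\Phi(\la\zeta)\geq c\br\la^4\ \text{ on }\Omega,\qquad \la\gamma W_b\subset\dd(\xi,\delta\br\la^{-1/2}).
\end{equation}
By \eqref{family}, $|J_{\la\gamma}|\asymp\br\la^{-4}$ on $W_b$.

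None of these choices involves the cover. Let now $X'=\Gamma'\backslash\hh$ with $[\Gamma:\Gamma']=D$, and let $\chi$ be the permutation representation of $\Gamma$ on $V=\ell^2(\Gamma/\Gamma')$. Using principal branches, set
\[g_s^*u=J_g^{s/2}\,\chi(g)^{-1}\,u\circ g,\qquad (L(s)u)_b=\sum_a\ \sum_{g:\,(g,b)\in E_a}g_s^*u_a .\]
For $\Re s>Q/2$ the sums converge, and $L(s)$ is a holomorphic family of bounded operators on $\mc H=\bigoplus_aH^\infty(W_a;V)$. The same formula defines an operator $L_\pl(s)$ on $\mc H_\pl=\bigoplus_aH^\infty(W_a\cap\{\rho=0\};V)$. The restriction map $\mathsf r:\mc H\to\mc H_\pl$ satisfies $\mathsf rL=L_\pl\mathsf r$. By \eqref{contract} we can fix $s_1\in\nn+\frac14$, $s_1>Q$, independent of the cover, such that $L(s_1)$ and $L_\pl(s_1)$ have norm at most $1/2$.

The \emph{marked points} of $W_a$ are the points $\xi_g$ for the finite part of $E_a$, together with the fixed points $\xi$ of its cusp families. For $M\in\nn$, let $\Pi:\mc H\to\mc J$ send $u$ to the Taylor polynomials of degree less than $M$ of all the $u_a$ at their marked points. Define $\Pi_\pl:\mc H_\pl\to\mc J_\pl$ in the same way. We give $\mc J$ and $\mc J_\pl$ the Hilbert norm of the coefficients. Then
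\begin{equation}\label{jets}
\dim\mc J_\pl\leq CDM^n,\qquad \|\Pi_\pl\|\leq e^{CM}.
\end{equation}

\begin{prop}\label{split}
Let $R\in\nn+\frac14$ with $R\geq8s_1$. There is an integer $M\leq CR$ such that
\[L(s)=A(s)+B(s)\Pi,\qquad L_\pl(s)=A_\pl(s)+B_\pl(s)\Pi_\pl\]
for $|s|\leq R$ and $\Re s>Q/2$, with the following properties.
\begin{enumerate}
\item $A$ and $A_\pl$ are holomorphic on $\{|s|\leq R\}$, of norm at most $1/2$.
\item $B$ and $B_\pl$ are meromorphic on $\{|s|\leq R\}$, with at most simple poles, all in $\frac12\zz$. Moreover $\|B_\pl(s_1)\|\leq e^{CR}$.
\item For $|s|=R$ and each integer $l\geq0$, $B_\pl(s)$ is the sum of an operator of norm at most $e^{C(l+1)R}$ and an operator of rank at most $C2^{-l}DR^n$.
\end{enumerate}
\end{prop}

\begin{proof}
In each term $g_s^*u_a$, split $u_a$ into its Taylor polynomial at the corresponding marked point and a remainder. The polynomials define $B(s)\Pi$ and the remainders define $A(s)$. We do the same on $\{\rho=0\}$.

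If $\|u\|\leq1$ and $r\leq1/2$, the remainder is at most $2r^M$ on $\dd(\xi,r\delta)$. By \eqref{contract} and \eqref{far}, the norms of $A(s)$ and $A_\pl(s)$ for $|s|\leq R$ are at most
\[e^{CR}\Big(2^{-M}+\sum_{\text{families}}\ \sum_{\la\in\Lambda'}\br\la^{2R-M/2}\Big),\]
with $C$ independent of $M$. This is at most $1/2$ if $M=\lceil C_1R\rceil$ with $C_1\geq2$ large, which proves (1). The bound at $s_1$ follows from the convergence of $\sum\sup|J_g|^{s_1/2}$. The finite parts of the $E_a$ contribute to $B$ and $B_\pl$ entire terms, of norm at most $e^{CR}$ for $|s|\leq R$.

Consider a cusp family. By \eqref{cayley}, each of the local coordinates at $\xi$, composed with $\mc C_\xi$, is a polynomial of weighted degree at most $4$ divided by $\Phi$. A Taylor polynomial of norm $1$ at $\xi$ thus becomes $P/\Phi^M$, where $P$ has weighted degree at most $4M$ and the sum $\|P\|$ of the norms of its coefficients is at most $e^{CR}$. By \eqref{family}, the contribution of the family is
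\[\Big(\frac{4c_\gamma}{\Psi(\gamma^{-1}\xi,z)}\Big)^{s/2}\chi(\gamma)^{-1}(\Sigma(s)P)(\zeta_\gamma(z)),\]
where
\begin{equation}\label{sigma}
(\Sigma(s)P)(\zeta)=\sum_{\la\in\Lambda'}\chi(\la)^{-1}\big(P\,\Phi^{-M-s/2}\big)(\la\zeta),\qquad\zeta\in\Omega .
\end{equation}
The prefactor is at most $e^{CR}$, and $\zeta_\gamma$ maps $\{\rho=0\}$ into $\{t=0\}$. So (2) and (3) follow from Lemma \ref{cusp} below.
\end{proof}

\subsection{The cusps}
We view $\Sigma(s)$ as an operator from the space of $V$-valued polynomials of weighted degree at most $4M$ to $H^\infty(\Omega;V)$.

\begin{lem}\label{cusp}
The family $\Sigma(s)$ extends meromorphically to $\{|s|\leq R\}$, with at most simple poles, all in $\frac12\zz$. For $|s|=R$ and each integer $l\geq0$, it is the sum of an operator of norm at most $e^{C(l+1)R}$ and an operator whose range, restricted to $\{t=0\}$, has dimension at most $C2^{-l}DR^n$.
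\end{lem}

\begin{proof}
Let $\|P\|\leq1$. All the constructions below are linear in $P$.

\emph{Reduction to a theta series.} Put $\sigma=M+s/2$. Since $R\leq\Re\sigma\leq|\sigma|\leq CR$, Stirling's formula gives $|R^\sigma/\Gamma(\sigma)|\leq e^{CR}$. Where $\Re\Phi>0$,
\[P\,\Phi^{-\sigma}=\frac{4R^\sigma}{\Gamma(\sigma)}\int_0^\infty f_\eps\,\eps^{2s-1}d\eps,\qquad f_\eps:=\eps^{4M}P\,e^{-R\eps^4\Phi}.\]
We insert this in \eqref{sigma}, and use repeatedly that $(1+x)^{CR}e^{-cRx^4}\leq e^{C'R}e^{-cx^4/2}$ for $x\geq0$. By \eqref{far}, the range $\eps\geq1$ contributes a term which is holomorphic in $s$ and bounded by $e^{CR}$. For each of the finitely many $\la\in\Lambda\setminus\Lambda'$, the integral $\int_0^1f_\eps(\la\zeta)\eps^{2s-1}d\eps$ has the same two properties. It is thus enough to prove the lemma for
\begin{equation}\label{mellin}
\int_0^1\Theta_\eps\,\eps^{2s-1}d\eps,\qquad\Theta_\eps(\zeta):=\sum_{\la\in\Lambda}\chi(\la)^{-1}f_\eps(\la\zeta).
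\end{equation}
The function $\Theta_\eps$ is entire and equivariant: $\Theta_\eps(\la\zeta)=\chi(\la)\Theta_\eps(\zeta)$. If $\br\zeta\leq\beta/\eps$, then \eqref{coerc} gives $|f_\eps(\la\zeta)|\leq e^{C_\beta R}e^{-c\eps^4\br\la^4}$. Hence, for every $\beta$,
\begin{equation}\label{theta}
|\Theta_\eps(\zeta)|\leq e^{C_\beta R}\eps^{-Q}\qquad\text{for }0<\eps\leq1,\ \br\zeta\leq\beta/\eps .
\end{equation}

\emph{Averaging along a central series.} By Mal'cev's theory \cite[Chapter 5]{CG}, $\Lambda$ is a lattice in a connected subgroup $N_k\subset N$ of some dimension $k\geq1$. The Lie algebra of $N_k$ has a basis $Y_1,\dots,Y_k$ such that $\la_j=\exp Y_j\in\Lambda$, each $N_j=\exp(\rr Y_1+\dots+\rr Y_j)$ is normal in $N_k$, and $\Lambda\cap N_j$ is a lattice in $N_j$.

Let $\Theta^j_\eps(\zeta)$ be the mean of $\nu\mapsto\Theta_\eps(\nu\zeta)$ over the compact quotient $(\Lambda\cap N_j\cap\ker\chi)\backslash N_j$, with $\Theta_\eps^0=\Theta_\eps$. It is $N_j$-invariant. It is still equivariant, because conjugation by $\Lambda$ preserves this quotient and its measure. It also equals the mean over a fixed bounded fundamental domain of $\Lambda\cap N_j$, followed by the orthogonal projection onto the vectors fixed by $\Lambda\cap N_j$. So it satisfies \eqref{theta}, with constants independent of the cover. We write
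\[\Theta_\eps=\Theta_\eps^k+\sum_{j=1}^k(\Theta_\eps^{j-1}-\Theta_\eps^j)\]
and treat each term in \eqref{mellin} separately.

\emph{The constant term.} Up to an orthogonal projection of $V$, $\Theta_\eps^k(\zeta)$ equals $\int_{N_k}f_\eps(\nu\zeta)d\nu$, where $\Lambda$ has covolume $1$. Split the Lie algebra of $N_k$ into its intersection with $\{v=0\}$ and a complement. Then $\nu=(v,w+\phi v)$, where $v$ and $w$ range over linear subspaces and $\phi$ is a linear map.

Write $\eps\cdot(v,w,t)=(\eps v,\eps^2w,\eps^2t)$. The expressions $\eps^{4M}P(\zeta)$ and $\eps^4\Phi(\zeta)$ are polynomials in $(\eps,\eps\cdot\zeta)$, with the same coefficients as $P$ and $\Phi$. Call them $\tilde P$ and $\tilde\Phi$. Rescaling $v$ and $w$ gives, for a fixed integer $\mu\geq1$,
\[\int_{N_k}f_\eps(\nu\zeta)d\nu=\eps^{-\mu}h(\eps,\zeta),\qquad
h=\int\big(\tilde Pe^{-R\tilde\Phi}\big)\big(\eps,(v,w+\eps\phi v)(\eps\cdot\zeta)\big)\,dv\,dw .\]
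For complex $|\eps|\leq2$ and $\zeta\in\Omega$, we have $\Re\tilde\Phi\geq c(|v|^4+|w|^2)-C$ in this integral, as in \eqref{coerc}. So $h$ is holomorphic in $\eps$ and bounded by $e^{CR}$ there. Its Taylor coefficients satisfy $|h_p(\zeta)|\leq e^{CR}2^{-p}$. The contribution to \eqref{mellin} is the projection of
\[\sum_{p\geq0}\frac{h_p(\zeta)}{2s-\mu+p}.\]
This has at most simple poles, in $\frac12\zz$, and is bounded by $e^{CR}$ on $|s|=R$.

\emph{The oscillating terms.} Fix $j$ and write $Y_j=(v_0,w_0)$. Every $\zeta\in\cc^{n+1}$ is uniquely of the form $\exp(xY_j)y$, with $x\in\cc$ and $y$ in the hyperplane $\{v\cdot v_0=0\}$, or $\{w\cdot w_0=0\}$ if $v_0=0$. This change of variables is polynomial in both directions, $t$ is one of the $n$ coordinates of $y$, and $\br\zeta\leq C(1+|x|+|y|)$. Fix $\beta$ with $\Omega\subset\{|x|,|y|\leq\beta\}$.

The function $\Theta_\eps^{j-1}-\Theta_\eps^j$ is multiplied by $\chi(\la_j)$ under $x\mapsto x+1$, so it is periodic in $x$. Its mean in $x$ vanishes, since $N_j=N_{j-1}\exp(\rr Y_j)$. By \eqref{theta}, it is bounded by $e^{CR}\eps^{-Q}$ for $|x|,|y|\leq(2\beta+2)/\eps$.

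Let $m=\lceil2R\rceil+Q+2$, and let $\varphi_\eps(x,y)$ be the Taylor polynomial of this function in $y$, of degree less than $m$. For $|x|\leq\beta+1$ and $|y|\leq\beta$, Cauchy's estimates give
\[|\Theta_\eps^{j-1}-\Theta_\eps^j-\varphi_\eps|\leq e^{CR}\eps^{m-Q},\qquad|\pl_x^m\varphi_\eps|\leq m!\,e^{CR}\eps^{m-Q}.\]
The Taylor remainder therefore contributes to \eqref{mellin} a holomorphic term bounded by $e^{CR}$. Likewise,
\[\psi(x,y)=\int_0^1\pl_x^m\varphi_\eps(x,y)\,\eps^{2s-1}d\eps\]
is holomorphic for $|s|\leq R$, and bounded by $R^me^{CR}$ for these $x,y$. As $\beta$ can be taken arbitrarily large, $\psi$ is entire in $x$. It has a Fourier expansion
\[\psi=\sum_{\omega\in\rr\setminus\{0\}}e^{i\omega x}\psi_\omega(y),\qquad\psi_\omega(y)\in V_\omega:=\ker(\chi(\la_j)-e^{i\omega}),\]
where the $\psi_\omega$ are polynomials of degree less than $m$. For $\Re s>Q/2$,
\begin{equation}\label{fourier}
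\int_0^1\varphi_\eps\,\eps^{2s-1}d\eps=\sum_{\omega\neq0}(i\omega)^{-m}e^{i\omega x}\psi_\omega(y),
\end{equation}
and the right side provides the holomorphic continuation to $\{|s|\leq R\}$.

We cut \eqref{fourier} at $\eta=2^{-l}R$. Distinct eigenspaces of $\chi(\la_j)$ are orthogonal, and frequencies with the same eigenspace differ by multiples of $2\pi$. Parseval's identity on the segment $[x,x+1]$ therefore gives, on $\Omega$,
\[\sum_\omega|e^{i\omega x}\psi_\omega(y)|^2\leq(R^me^{CR})^2 .\]
In each class modulo $2\pi$, the sum of $|\omega|^{-2m}$ over $|\omega|>\eta$ is at most $C(1+\eta)\eta^{-2m}$. We apply Cauchy--Schwarz within each class and orthogonality between classes. This bounds the part $|\omega|>\eta$ of \eqref{fourier} by
\[e^{CR}(R/\eta)^m\leq e^{C(l+1)R}.\]

On $\{t=0\}$, the remaining part lies in the span of the functions $e^{i\omega x}y^\alpha\mathbf v$ with $0<|\omega|\leq\eta$, $\mathbf v\in V_\omega$, and $y^\alpha$ a monomial of degree less than $m$ in $n-1$ variables. Now $\chi(\la_j)$ is a permutation matrix. A cycle of length $p$ contributes each frequency of $\frac{2\pi}p\zz$ once, and at most $p\eta/\pi$ of these satisfy $0<|\omega|\leq\eta$. Summing over the cycles,
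\[\sum_{0<|\omega|\leq\eta}\dim V_\omega\leq D\eta/\pi .\]
The span thus has dimension at most $D\eta\,m^{n-1}\leq C2^{-l}DR^n$.
\end{proof}

\subsection{The indicial equation}
We say that $u\in\mc H$ is a \emph{solution at $s$} if each $\rho^{s/2}u_a$ is annihilated by $\Delta-s(Q-s)$ on $W_a\cap\hh$. Solutions form a closed subspace. It is preserved by $L(s)$, because
\begin{equation}\label{cocycle}
\rho^{s/2}g_s^*u=\chi(g)^{-1}(\rho^{s/2}u)\circ g .
\end{equation}
Let $\Pi'_\pl:\mc H_\pl\to\mc J'_\pl$ be defined like $\Pi_\pl$, with $2M$ in place of $M$.

\begin{lem}\label{indicial}
There is a meromorphic family $I(s):\mc J'_\pl\to\mc J$, with at most simple poles, all in $\frac Q2-\{1,2,\dots\}$, such that $\Pi u=I(s)\Pi'_\pl\mathsf ru$ for every solution $u$ at a point $s$ outside this set.
\end{lem}

\begin{proof}
Near a marked point $\xi$ use the coordinates $\mc C_{-\xi}$, and write $\rho^{s/2}u_a=t^{s/2}\sum_jt^jf_j(v,w)$. The factor $(\rho/t)^{s/2}=(4/\Phi)^{s/2}$ is entire in $s$ and does not vanish. By \eqref{lap},
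\[j(s+j-Q/2)f_j=-\mc L_1f_{j-1}-\mc L_2f_{j-2}.\]
So $f_j$ is obtained from $f_0$ by a differential operator of order at most $2j$, polynomial in $s$, divided by $\prod_{p=1}^j(s+p-Q/2)$. The Taylor coefficients of $u_a$ of degree less than $M$ are thus expressed through those of $\mathsf ru_a$ of degree less than $2M$, with the stated poles.
\end{proof}

\subsection{The model resolvent}\label{model}
The resolvent $R_\hh(s)$ is meromorphic on $\cc$ (see \cite{MW,HP}). Its kernel is a Jacobi function of the second kind: with $\tau=\cosh^{-2}d(x,z)$, it equals
\begin{equation}\label{green}
\frac1{4\pi^{(n+1)/2}}\sum_{j\geq0}\frac{\Gamma(\frac s2+j)\,\Gamma(\frac{s+1-q}2+j)}{j!\,\Gamma(s-\frac Q2+1+j)}\,\tau^{s/2+j}.
\end{equation}

We need a bound on the ranks of its residues. If $q=0$, the numerator is a non-vanishing entire multiple of $\Gamma(s+2j)$. If $q$ is odd, $Q$ is even, and the denominator has a pole wherever the numerator has one. In both cases the poles are simple and lie at integers $-k\leq0$, with $k$ even if $q\neq0$, and only the terms with $2j\leq k$ contribute. By \eqref{dist}, the range of the residue consists of eigenfunctions $\rho^{-k/2}p$, with $p$ a polynomial of degree at most $k$; for $q=0$ we use that $\Psi$ is a square. Such an eigenfunction is determined by its Cauchy data on a hyperplane through $o$. The residue at $-k$ therefore has rank at most $2(k+1)^n$.

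Let $\mathbf e\in V$ be the indicator function of the coset $\Gamma'$. For $f\in L^2(\mc O)$ define $U(s)f\in\mc H$ by
\[(U(s)f)_0=\big(\rho^{-s/2}R_\hh(s)f\big)\,\mathbf e,\qquad (U(s)f)_a=0\quad(a\geq1).\]
The first function extends holomorphically to $W_0$ by \eqref{dist}, \eqref{lower0} and \eqref{green}. The family $U(s)$ is meromorphic, with simple poles obeying the same rank bound. Since $W_0\cap\mc O=\emptyset$, $U(s)f$ is a solution at $s$.

\section{Counting the resonances}\label{count}

Let $T(s)$ be a meromorphic family of operators with polar part $\sum_{j=1}^pT_j(s-s_0)^{-j}$ at $s_0$. Its \emph{multiplicity} at $s_0$ is the dimension of the space of polar parts of $T(s)f(s)$, where $f$ ranges over holomorphic vectors. Equivalently, it is the rank of the block Hankel operator $(T_{i+j-1})_{i,j\geq1}$. We use three elementary properties.
\begin{itemize}
\item[(a)] The multiplicity of a sum or of a product is at most the sum of the multiplicities. For a product $T'T$, the $f$ with $Tf$ holomorphic form a subspace whose codimension is the multiplicity of $T$, and on this subspace only polar parts of $T'$ occur.
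\item[(b)] If the domain has finite dimension $m$, the multiplicity is at most $pm$.
\item[(c)] For a holomorphic square matrix $T$ with $\det T\not\equiv0$, the multiplicity of $T^{-1}$ is the order of vanishing of $\det T$, by the Smith normal form.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{cont}]
We treat the cover $X'$ directly. For $\Re s>Q$, the kernel of $R_{X'}(s)$ lifts to the sum over $\Gamma'$ of the translates of \eqref{green}. Let $R_{\mc O}(s)$ be the operator on $L^2(\mc O)$ with this lifted kernel, so that
\[R_{\mc O}(s)f=\sum_{g\in\Gamma}\br{\chi(g)^{-1}\mathbf e,\mathbf e}_V\,(R_\hh(s)f)\circ g .\]
For $s$ near $s_1$, put $u(s)=\sum_{k\geq0}L(s)^kU(s)f$. By \eqref{words} and \eqref{cocycle},
\begin{equation}\label{poincare}
R_{\mc O}(s)f=\sum_{h\in F_0\cap\Gamma'}(R_\hh(s)f)\circ h+\rho^{s/2}\sum_{a\geq1}\sum_{h\in F_a}\br{h_s^*u_a(s),\mathbf e}_V .
\end{equation}
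Both sums are finite.

The vector $u(s)$ is a solution at $s$. It satisfies $(1-A)u=Uf+B\Pi u$ and $\mathsf ru=(1-L_\pl)^{-1}\mathsf rUf$. By Lemma \ref{indicial},
\begin{equation}\label{formula}
u=(1-A)^{-1}\Big(1+BI\,\Pi'_\pl(1-L_\pl)^{-1}\mathsf r\Big)Uf .
\end{equation}
Let $\mc K(s)=\Pi_\pl(1-A_\pl(s))^{-1}B_\pl(s)$, an endomorphism of the finite-dimensional space $\mc J_\pl$. Near $s_1$ the operator $1-L_\pl$ is invertible. Hence so is $1-\mc K$, and
\begin{align}
(1-\mc K)^{-1}&=1+\Pi_\pl(1-L_\pl)^{-1}B_\pl,\label{invK}\\
(1-L_\pl)^{-1}&=\Big(1+(1-A_\pl)^{-1}B_\pl(1-\mc K)^{-1}\Pi_\pl\Big)(1-A_\pl)^{-1}.\label{invL}
\end{align}

By Proposition \ref{split}, $\sin(2\pi s)B_\pl(s)$ and
\[\mc D(s):=\det\big(\sin(2\pi s)(1-\mc K(s))\big)\]
are holomorphic on $\{|s|\leq R\}$, and $\mc D(s_1)\neq0$. So \eqref{invL} continues $(1-L_\pl)^{-1}$ to this disc. By (a) and (c), its multiplicities are at most the orders of the zeros of $\mc D$. Formulas \eqref{formula} and \eqref{poincare} then continue $R_{\mc O}(s)$, with finite multiplicities.

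Since $R$ and $\mc O$ are arbitrary, this continues the kernel of $R_{X'}(s)$ to $\cc$. The kernels of the polar coefficients at $s_0$ are annihilated, in each variable, by a power of $\Delta-s_0(Q-s_0)$. They are therefore real analytic. It follows that the order of the pole and the rank of the Hankel operator do not depend on $\mc O$. Thus $R_{X'}(s)$ is meromorphic, with the same finite multiplicities as $R_{\mc O}(s)$ for any one ball $\mc O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\mc O$ of radius $1$, and let $R$ be as in Proposition \ref{split}. We add up the multiplicities of the factors in \eqref{poincare} and \eqref{formula}. By Section \ref{model}, $R_\hh$ and $U$ have total multiplicity at most $CR^{n+1}$ in $\{|s|\leq R\}$. The family $BI$ has at most $CR$ poles there, of order at most $2$, and its domain $\mc J'_\pl$ has dimension at most $CDR^n$. By (a) and (b),
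\begin{equation}\label{reduce}
\mc N_{X'}(R/4)\leq CDR^{n+1}+\#\{s:\ |s|\leq R/4,\ \mc D(s)=0\},
\end{equation}
where zeros are counted with their order.

Let $|s|=R$. By \eqref{jets} and Proposition \ref{split}, for each $l\geq0$ at most $C2^{-l}DR^n$ of the singular values $\mu_j$ of $\mc K(s)$ exceed $e^{C(l+1)R}$. Weyl's inequality gives
\begin{align*}
\log|\mc D(s)|&\leq2\pi R\dim\mc J_\pl+\sum_j\log(1+\mu_j)\\
&\leq CR\dim\mc J_\pl+CR\sum_{l\geq0}2^{-l}DR^n\leq CDR^{n+1}.
\end{align*}
By the maximum principle, this bound holds in the whole disc $\{|s|\leq R\}$.

At $s_1$ we have $\sin(2\pi s_1)=1$, and \eqref{invK} gives $\|(1-\mc K(s_1))^{-1}\|\leq e^{CR}$. Hence
\[\log|\mc D(s_1)|\geq-CR\dim\mc J_\pl\geq-CDR^{n+1}.\]
Since $s_1\leq R/8$, Jensen's formula in the disc of centre $s_1$ and radius $7R/8$ shows that $\mc D$ has at most $CDR^{n+1}$ zeros in $\{|s-s_1|\leq3R/8\}$. This set contains $\{|s|\leq R/4\}$. By \eqref{reduce}, $\mc N_{X'}(R/4)\leq CDR^{n+1}$ for all $R\in\nn+\frac14$ with $R\geq8s_1$. As $s_1$ does not depend on the cover and $\mc N_{X'}$ is non-decreasing, the theorem follows.
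\end{proof}

\end{document}
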